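\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\h}{\operatorname{h}}
\newcommand{\hF}{\operatorname{h}_{\mathrm F}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
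\newtheorem{example}[theorem]{Example}

\begin{document}

\title{An arithmetic Baker--Khovanski\u{\i} inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G40; Secondary 11G50, 11R06, 14M25}
\keywords{Faltings height, Mahler measure, Newton polytopes, Ronkin
  functions, canonical forms}

\begin{abstract}
  We determine how large the Faltings height of a variety can be, given
  a defining equation. For a plane curve of degree $d$ and geometric
  genus $g\ge1$, with arbitrary singularities, it is less than
  $g(\h(f)+\log d)$, where $\h(f)$ is the Mahler height of the equation.
  Both terms are optimal. The explicit bound of this type available so
  far had a coefficient doubly exponential in $g$.

  This is a special case of an inequality for hypersurfaces of any
  dimension, whose main term is a sum over interior lattice points of
  the Newton polytope. It is an arithmetic counterpart of the genus bound
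  of Baker and Khovanski\u{\i}, and a higher dimensional counterpart of
  Mahler's inequality for the discriminant.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A theorem of Baker says that the genus of a plane curve is at most the
number of lattice points in the interior of its Newton polygon
\cite{Bak}. Khovanski\u{\i} extended it to the geometric genus of
hypersurfaces of any dimension, and showed that equality holds for
generic coefficients \cite{Kho}. An intrinsic invariant of a variety is
thus controlled by any of its equations, with no information needed
about the singularities.

Over a number field, the canonical forms of a variety make up a
Hermitian vector bundle. Its rank is the geometric genus, and its degree
is the \emph{Faltings height}. Effective results on curves and their
Jacobians are usually stated in terms of this height, whereas curves
are usually given by equations. This raises the problem of finding the
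best bound for the Faltings height in terms of the degree and the height
of an equation. In this paper we solve it in every dimension, with the
optimal coefficient for both quantities.

Let $n\ge1$ and let $f\in\Qbar[z_1^{\pm1},\dots,z_{n+1}^{\pm1}]$ be an
irreducible Laurent polynomial. Let $X\subset\Gm^{n+1}$ be its zero set,
$\Delta\subset\RR^{n+1}$ its Newton polytope, and
\[
  V=(n+1)!\,\vol(\Delta).
\]
We have $V\le d^{n+1}$ when $f$ is a polynomial of degree $d$. We write
$p_g$ for the geometric genus of a smooth projective model of $X$, and
$\hF(X)$ for the stable Faltings height of~$X$
(Definition~\ref{def:height}). When $X$ is a curve, this is the stable
Faltings height of its Jacobian, normalized as in \cite{Fal83}.

Choose a number field $K$ containing the coefficients of $f$. For each
place $v$ of $K$ set $n_v=[K_v:\QQ_v]/[K:\QQ]$ and let
$\rho_{f,v}\colon\RR^{n+1}\to\RR$ be the $v$-adic Ronkin function of $f$.
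Its value at $u$ is the logarithm of the Mahler measure of $f$ with radii
$\e^{u_i}$ if $v$ is Archimedean, and of the Gauss norm with these radii
otherwise, see \S\ref{sec:roof}. The \emph{Mahler height} and the
\emph{roof function} of $f$ are
\[
  \h(f)=\sum_v n_v\,\rho_{f,v}(0),\qquad
  \vartheta(m)=\sum_v n_v\inf_{u\in\RR^{n+1}}
  \big(\rho_{f,v}(u)-\langle m,u\rangle\big)\quad(m\in\Delta).
\]
The roof function is concave and satisfies $0\le\vartheta\le\h(f)$. If
$f$ has coprime integer coefficients, then $\h(f)$ is its logarithmic
Mahler measure.

Our main result is the following.

\begin{theorem}\label{thm:main}
  Suppose that $p_g\ge1$. There is a set $E$ of $p_g$ lattice points in
  the interior of $\Delta$ such that
  \begin{equation}\label{eq:main}
    \hF(X)\le\sum_{m\in E}\vartheta(m)
    +\frac{p_g}{2}\log\frac{V}{(4\pi)^n}.
  \end{equation}
  In particular,
  \begin{equation}\label{eq:coarse}
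    \hF(X)\le p_g\Big(\h(f)+\frac12\log\frac{V}{(4\pi)^n}\Big).
  \end{equation}
\end{theorem}

No hypothesis is made on the singularities of $X$. For a plane curve of
degree $d$ and geometric genus $g$, we obtain
\begin{equation}\label{eq:plane}
  \hF(X)\le g\Big(\h(f)+\log d-\frac12\log(4\pi)\Big).
\end{equation}
These bounds should be set beside Mahler's inequality \cite{Mah} for a
primitive separable polynomial $f\in\ZZ[z]$ of degree $d$, which reads
\[
  \frac12\log|\operatorname{disc}(f)|\le(d-1)\h(f)+\frac d2\log d .
\]

The roof function can be much smaller than $\h(f)$, as the next example
shows.

\begin{example}\label{ex:hyp}
  Let $f=y^2-P(x)$ with $P\in\ZZ[x]$ squarefree of degree $2g+1$ or
  $2g+2$, $g\ge1$, and let $L$ be the sum of the absolute values of the
  coefficients of $P$. The interior lattice points of $\Delta$ have the
  form $(i,1)$. Taking $u=(0,\frac12\log L)$ at the Archimedean place
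  and $u=0$ at the other ones, we find
  $\vartheta(i,1)\le\frac12\log L$. Since $V\le4g+4$,
  \[
    \hF(X)\le\frac g2\log\frac{(g+1)L}{\pi}.
  \]
\end{example}

Our second result shows that neither term of the bound can be improved.

\begin{theorem}\label{thm:sharp}
  Let $n\ge1$.
  \begin{enumerate}
  \item For each $d\ge n+2$ there is a sequence of smooth hypersurfaces
    of degree $d$ in $\PP^{n+1}_\QQ$ whose equations $f$ satisfy
    $\h(f)\to\infty$ and
    \[
      \hF(X)=p_g\h(f)+O(1).
    \]
  \item Set $N=n+2$. Let $q\ge8$ be an integer and $T\ge2N$ a power of
    $2$. The form
    \begin{equation}\label{eq:family}
      F=\sum_{i\in\ZZ/N\ZZ}Z_i^{Nq}Z_{i+1}+T\,Z_0\,(Z_0\cdots Z_{N-1})^{q}
    \end{equation}
    defines a smooth hypersurface of degree $d=Nq+1$. For
    $f=F(1,z_1,\dots,z_{n+1})$, the two sides of \eqref{eq:main} differ
    by at most $c(n)\,p_g\log\log T$, where $c(n)$ depends only on $n$.
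    For $T$ fixed and $q\to\infty$, the height $\h(f)$ is bounded and
    \[
      \hF(X)=\frac{n+1}{2}\,p_g\log d+O(p_g).
    \]
  \end{enumerate}
\end{theorem}

The closest earlier result is due to R\'emond \cite{Rem}, who bounded the
theta height of the Jacobian of a curve linearly in the height of a
projective model. Combined with the comparison theorem of Bost, David
and Pazuki \cite{Paz}, it bounds $\hF(X)$ with a coefficient that is
doubly exponential in the genus. Javanpeykar \cite{Jav} gave a bound that
is polynomial in the Belyi degree, a quantity which can be exponential
in the height of an equation. We know of no earlier explicit bound for
general varieties of higher dimension. We come back to these comparisons
in \S\ref{sec:examples}.

The proof writes each canonical form as the residue of a quotient $A/f$,
and shows that at every place the norm of the form controls the leading
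coefficient of $A$. Both the Archimedean and the non-Archimedean
estimates come from Lagrange interpolation along the fibers of a
coordinate projection. Since they hold for each form separately, we
never have to compute the adjoint conditions imposed by the
singularities, nor a stable model. Roof functions were introduced by
Burgos Gil, Philippon and Sombra \cite{BPS}. Mart\'inez and Sombra
attached them to Laurent polynomials to bound the height of isolated
zeros \cite{MS}. The version that we use, built from Ronkin functions, is
that of Gualdi \cite{Gua}.

Theorem~\ref{thm:main} extends to arbitrary codimension. For a projective
variety $X$, let $\h(\Ch_X)$ be the Mahler height of its Chow form.

\begin{theorem}\label{thm:chow}
  Let $X\subset\PP^r_{\Qbar}$ be an irreducible variety of dimension
  $n\ge1$, degree $d$ and geometric genus $p_g$. Then
  \[
    \hF(X)\le p_g\Big(\h(\Ch_X)+\frac12\log\frac{d^{n+1}}{(4\pi)^n}\Big).
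  \]
\end{theorem}

In \S\ref{sec:forms} we recall the proof of the genus bound. In
\S\ref{sec:heights} we define Faltings heights, and in \S\ref{sec:roof}
we collect the properties of roof functions that we need.
Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}.
Theorems~\ref{thm:sharp} and~\ref{thm:chow} are proved in
\S\ref{sec:examples}, where we also bound other Arakelov invariants of
curves.

\section{Canonical forms and Newton polytopes}\label{sec:forms}

This section contains the classical description of the canonical forms
of a hypersurface of a torus. We refer to \cite{Ful} for toric varieties.

Let $K$ be a field of characteristic zero and $X$ a geometrically
integral variety over $K$ of dimension $n\ge1$. Let $\widetilde X$ be a
smooth projective model of $X$. The space of \emph{canonical forms}
\[
  \Omega(X)=H^0(\widetilde X,\Omega^n_{\widetilde X})
  \subset\Omega^n_{K(X)/K}
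\]
does not depend on $\widetilde X$ and commutes with field extensions. Its
dimension is $p_g$.

Suppose that $X\subset\Gm^{n+1}$ is defined by an absolutely irreducible
Laurent polynomial $f$ with Newton polytope $\Delta$. We write the
coordinates as $z=(x,y)$ with $x=(x_1,\dots,x_n)$, and set
$\frac{\dd x}{x}=\frac{\dd x_1}{x_1}\wedge\dots\wedge\frac{\dd x_n}{x_n}$
and $\frac{\dd z}{z}=\frac{\dd y}{y}\wedge\frac{\dd x}{x}$. For a Laurent
polynomial $A$, let $\omega_A$ be the Poincar\'e residue of
$\frac Af\frac{\dd z}{z}$ along $X$. If $\Delta$ has nonempty interior,
then
\begin{equation}\label{eq:residue}
  \omega_A=\frac{A}{y\,\partial_yf}\,\frac{\dd x}{x},
\end{equation}
and the same formula holds, up to sign, with any other coordinate in the
role of $y$.

\begin{proposition}\label{prop:adjoint}
  Every element of $\Omega(X)$ is of the form $\omega_A$ for a unique
  Laurent polynomial $A$ whose exponents lie in the interior of $\Delta$.
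\end{proposition}

\begin{proof}
  Let $Y$ be a smooth projective toric variety whose fan refines the
  normal fan of $\Delta$, and let $\overline X$ be the closure of $X$ in
  $Y$. The trace map of a resolution of singularities embeds $\Omega(X)$
  in the space of global sections of the dualizing sheaf
  $\omega_{\overline X}=\omega_Y(\overline X)|_{\overline X}$. The group
  $H^1(Y,\omega_Y)$ is dual to $H^n(Y,\cO_Y)=0$, so each such section is
  the residue of a global section of $\omega_Y(\overline X)$. The latter
  are the forms $\frac Af\frac{\dd z}{z}$ such that
  \[
    \langle m,w\rangle>\min_{m'\in\Delta}\langle m',w\rangle
  \]
  for every exponent $m$ of $A$ and every generator $w$ of a ray of the
  fan. This says that $m$ is in the interior of $\Delta$.

  If $\omega_A=0$, then $f$ divides $A$. The Newton polytope of a nonzero
  multiple of $f$ contains a translate of $\Delta$, so it cannot lie in
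  the interior of $\Delta$. Hence $A=0$.
\end{proof}

The bound of Baker and Khovanski\u{\i} follows at once. We call the
polynomials $A$ that correspond to elements of $\Omega(X)$ the
\emph{adjoints} of $f$.

\begin{definition}\label{def:E}
  Order $\ZZ^{n+1}$ lexicographically, comparing the exponents of $y$
  first. We denote by $E$ the set of leading exponents of the nonzero
  adjoints of $f$.
\end{definition}

This set consists of $p_g$ interior lattice points of $\Delta$, and it
does not change when $K$ is extended.

\section{Faltings heights of varieties}\label{sec:heights}

Let now $K$ be a number field with ring of integers $\cO_K$. For each
place $v$, we normalize $|\cdot|_v$ so that it extends the usual real or
$p$-adic absolute value of $\QQ$. The product formula then holds with the
weights $n_v$.

By a \emph{regular model} of $X$ we mean a regular integral scheme $\cX$,
flat and quasi-projective over $\cO_K$, with function field $K(X)$. It
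has an invertible canonical sheaf $\omega_{\cX/\cO_K}$, with generic
stalk $\Omega^n_{K(X)/K}$, and there is a natural map
$\Omega^n_{\cX/\cO_K}\to\omega_{\cX/\cO_K}$. For these facts, and for the
adjunction formula used below, see \cite[\S6.4]{Liu}.

A form in $\Omega(X)$ is \emph{integral} if it is a global section of
$\omega_{\cX/\cO_K}$ for every regular model $\cX$. The integral forms
make up an $\cO_K$-module $\Lambda(X/K)$, which is a lattice in
$\Omega(X)$. Indeed, it is finitely generated, since it consists of
sections of a coherent reflexive sheaf on a normal projective model. To
see that it spans, take a flat projective $\cO_K$-scheme $\cX_0$ with
generic fiber $\widetilde X$. The rational map from a regular model to
$\cX_0$ is defined in codimension one, so the forms coming from
$H^0(\cX_0,\Omega^n_{\cX_0/\cO_K})$ are integral. For the same reason,
they remain integral over every finite extension of $K$.

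For a finite place $v$, we give $\det\Omega(X)$ the norm $\|\cdot\|_v$
for which a local generator of $\det\Lambda(X/K)$ has norm $1$. For an
Archimedean place $v$, induced by an embedding $\sigma\colon K\to\CC$, we
give it the determinant of the Hermitian norm
\[
  \|\omega\|_v^2=2^{-n}\Big|\int_{\widetilde X_\sigma(\CC)}
  \omega\wedge\overline\omega\,\Big|.
\]
In local coordinates, this is the integral of the squared modulus of the
coefficient of $\omega$ with respect to the Lebesgue measure.

\begin{definition}\label{def:height}
  The \emph{Faltings height of $X$ over $K$} is
  \[
    \hF(X/K)=-\sum_vn_v\log\|\eta\|_v,
  \]
  where $\eta$ is any nonzero element of $\det\Omega(X)$. The
  \emph{stable Faltings height} of $X$ is
  \[
    \hF(X)=\limsup_{K'}\,\hF(X_{K'}/K'),
  \]
  the limit being taken along the directed set of finite extensions of
  $K$ in $\Qbar$.
\end{definition}

The stable height is a birational invariant of $X_{\Qbar}$, and it is
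zero when $p_g=0$. We need two facts about integral forms.

\begin{lemma}\label{lem:integral}
  \begin{enumerate}
  \item If $\cX$ is a projective regular model of $X$, then
    $\Lambda(X/K)=H^0(\cX,\omega_{\cX/\cO_K})$.
  \item Let $x_1,\dots,x_n$ be a transcendence basis of $K(X)$ and $v$ a
    finite place. Let $R\subset K(x)$ be the valuation ring of the
    $v$-adic Gauss norm and $B$ its integral closure in $K(X)$. If
    $a\frac{\dd x}{x}$ is integral, then
    $\Tr_{K(X)/K(x)}(aB)\subset R$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\cX'$ be another regular model. After removing from it a closed
  subset of codimension at least two, we have a birational morphism
  $\varphi\colon\cX'\to\cX$. It is a local complete intersection because
  both schemes are regular. By adjunction,
  $\omega_{\cX'/\cO_K}=\varphi^*\omega_{\cX/\cO_K}\otimes\omega_{\cX'/\cX}$,
  and the natural map $\cO_{\cX'}\to\omega_{\cX'/\cX}$ gives an inclusion
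  $\varphi^*\omega_{\cX/\cO_K}\subset\omega_{\cX'/\cO_K}$. This proves
  (1).

  For (2), let $\cX$ be the regular locus of the normalization of
  $\mathbb G^n_{\mathrm m,\cO_K}$ in $K(X)$. It is a regular model, and
  the localizations of $B$ are among its local rings. By adjunction, its
  canonical sheaf restricts to $\omega_{B/R}\frac{\dd x}{x}$ on
  $\operatorname{Spec}(B)$. Finally, $\omega_{B/R}$ is the inverse
  different of $B$ over $R$.
\end{proof}

If $X$ is a curve with semistable reduction over $K$, then (1) applies
to its minimal regular model. Hence $\hF(X)$ is the usual stable
Faltings height of the curve, which is that of its Jacobian.

\section{Ronkin functions and roof functions}\label{sec:roof}

The material in this section is standard, see \cite{PR} and \cite{Gua}.
Our signs are chosen so that Ronkin functions are convex. For a compact
convex set $C$ we write $H_C(u)=\max_{m\in C}\langle m,u\rangle$.

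\begin{definition}
  Let $f=\sum_mc_mz^m$ be a nonzero Laurent polynomial over $K$ in $l$
  variables, with Newton polytope $\Delta$. Its \emph{$v$-adic Ronkin
  function} is given, for $u\in\RR^l$, by
  \[
    \rho_{f,v}(u)=
    \begin{cases}
      \displaystyle\frac{1}{(2\pi)^l}\int_{[0,2\pi]^l}
      \log|f^\sigma(\e^{u+i\theta})|\,\dd\theta
      &\text{if $v$ is induced by }\sigma\colon K\to\CC,\\[3mm]
      \displaystyle\max_m\big(\log|c_m|_v+\langle m,u\rangle\big)
      &\text{if $v$ is finite}.
    \end{cases}
  \]
  Its \emph{$v$-adic roof function} is given, for $m\in\Delta$, by
  \begin{equation}\label{eq:roof}
    \vartheta_v(m)=\inf_{u\in\RR^l}
    \big(\rho_{f,v}(u)-\langle m,u\rangle\big).
  \end{equation}
\end{definition}

The function $\rho_{f,v}$ is convex, and $\rho_{f,v}-H_\Delta$ is bounded
from above. Moreover
\begin{equation}\label{eq:vertex}
  \rho_{f,v}(u)\ge\log|c_m|_v+\langle m,u\rangle
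  \quad\text{for every vertex $m$ of $\Delta$}.
\end{equation}
In the Archimedean case this follows from Jensen's formula. For all but
finitely many $v$ we have $\rho_{f,v}=H_\Delta$ and $\vartheta_v=0$. So
$\h(f)=\sum_vn_v\rho_{f,v}(0)$ and $\vartheta=\sum_vn_v\vartheta_v$ are
finite sums. They do not depend on $K$, and
$\h(f_1f_2)=\h(f_1)+\h(f_2)$.

\begin{lemma}\label{lem:roof}
  \begin{enumerate}
  \item We have $\rho_{f,v}(u+w)\le\rho_{f,v}(u)+H_\Delta(w)$ for all
    $u,w\in\RR^l$.
  \item We have $0\le\vartheta\le\h(f)$ on $\Delta$.
  \item For each interior lattice point $m$ of $\Delta$, the infimum in
    \eqref{eq:roof} is attained. If $K$ contains a suitable number field
    $K_0$, depending only on $f$, then for each finite place $v$ it is
    attained at a point of $(\log|K^\times|_v)^l$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By convexity, $(\rho_{f,v}(u+tw)-\rho_{f,v}(u))/t$ is nondecreasing in
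  $t>0$. Its limit at infinity is at most $H_\Delta(w)$, which gives (1).

  Taking $u=0$ in \eqref{eq:roof} gives $\vartheta\le\h(f)$. By
  \eqref{eq:vertex} and the product formula, $\vartheta$ is nonnegative
  at the vertices of $\Delta$. As it is concave, we get (2).

  If $m$ is interior, then \eqref{eq:vertex} shows that
  $\rho_{f,v}(u)-\langle m,u\rangle$ tends to infinity with $u$, so it
  has a minimum. If $v$ is finite and all nonzero coefficients of $f$ are
  $v$-adic units, this minimum is attained at $0$. Over a fixed field of
  definition of $f$, finitely many finite places remain. For such a
  place, of residue characteristic $p$, we have a linear program with
  rational data, whose minimum is attained in $(\QQ\log p)^l$. It is
  enough that $K_0$ contain this field of definition and a suitable root
  of each of these primes $p$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

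We keep the notation of \S\ref{sec:forms}, with $K$ a number field and
$p_g\ge1$. Multiplying $f$ and its adjoints by the same monomial does not
change the forms $\omega_A$, and it translates $\Delta$, $E$ and the roof
functions by the same vector. We may thus assume that
\[
  f=\sum_{j=0}^bf_j(x)\,y^j,\qquad f_0f_b\ne0 .
\]
Each adjoint then has the form $A=\sum_{j=1}^{b-1}A_j(x)\,y^j$.

We start with the finite places. For curves that are nondegenerate with
respect to their $v$-adic Newton polygon, Dokchitser \cite{Dok} has
determined the integral forms exactly. We need only an inequality, but
for every $f$.

\begin{proposition}\label{prop:finite}
  Let $A$ be a nonzero adjoint such that $\omega_A$ is integral, and let
  $v$ be a finite place. Then
  \[
    \rho_{A,v}(u)\le\rho_{f,v}(u)\quad\text{for all }
    u\in(\log|K^\times|_v)^{n+1}.
  \]
\end{proposition}

\begin{proof}
  Multiplying the coordinates by elements of $K^\times$ preserves
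  $\frac{\dd z}{z}$ and translates both Ronkin functions by the same
  vector, so we may assume that $u=0$. Multiplying $f$ and $A$ by the
  same constant, we may also assume that $f$ has Gauss norm $1$. With $R$
  and $B$ as in Lemma~\ref{lem:integral}(2), we have to show that every
  $A_j$ lies in $R$.

  Let $Y$ be an indeterminate. Up to a factor in $K(x)^\times$, the
  polynomial $f(x,Y)$ is the minimal polynomial of $y\in K(X)$ over
  $K(x)$. Set
  \[
    G(Y)=\frac{f(x,Y)}{Y-y}\in K(X)[Y].
  \]
  By Gauss's lemma, for each extension to $K(X)$ of the absolute value of
  $K(x)$, the Gauss norm of $G$ is $1/\max(1,|y|)\le1$. Hence
  $G\in B[Y]$. Write $\omega_A=a\frac{\dd x}{x}$ with
  $a=A/(y\,\partial_yf)$. Since $A(x,Y)/Y$ is a polynomial of degree less
  than $b$, Lagrange interpolation at the conjugates of $y$ gives
  \[
    \frac{A(x,Y)}{Y}=\Tr_{K(X)/K(x)}\big(a\,G(Y)\big),
  \]
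  where the trace is applied to each coefficient. By
  Lemma~\ref{lem:integral}(2), the right-hand side lies in $R[Y]$.
\end{proof}

At an Archimedean place, Gauss's lemma fails by a factor exponential
in~$b$. The next lemma replaces it. The first step of its proof is a
standard estimate for Krylov subspaces, compare \cite{Mor}.

\begin{lemma}\label{lem:onevar}
  Let $P=c\prod_{j=1}^b(Y-y_j)\in\CC[Y]$ have distinct nonzero roots, and
  let $Q=q_1Y+\dots+q_kY^k$ with $1\le k\le b$. Then, for every $r>0$,
  \[
    \sum_{j=1}^b\Big|\frac{Q(y_j)}{y_jP'(y_j)}\Big|^2\ge
    \frac1b\,\frac{|q_k|^2\,r^{2k}}{M_r(P)^2},\qquad\text{where }
    M_r(P)=|c|\prod_{j=1}^b\max(r,|y_j|).
  \]
\end{lemma}

\begin{proof}
  Order the roots so that $|y_1|\ge\dots\ge|y_b|$, and set $s=b-k$. Let
  $D$ be the diagonal matrix with entries $y_j$ and let
  $\xi=(1,\dots,1)\in\CC^b$. The vectors $\xi,D\xi,\dots,D^s\xi$ are
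  linearly independent. Set
  $\zeta=\xi\wedge D\xi\wedge\dots\wedge D^{s-1}\xi$, with $\zeta=1$ if
  $s=0$. The distance from $D^s\xi$ to the span of the preceding vectors
  is
  \[
    \frac{\|\xi\wedge D\xi\wedge\dots\wedge D^s\xi\|}{\|\zeta\|}
    \le\|\xi\|\,\frac{\|({\textstyle\bigwedge^s}D)\,\zeta\|}{\|\zeta\|}
    \le\sqrt b\,|y_1\cdots y_s| .
  \]
  In other words, there is a monic polynomial $W$ of degree $s$ such that
  \[
    \sum_j|W(y_j)|^2\le b\,|y_1\cdots y_s|^2 .
  \]
  The polynomial $WQ/Y$ has degree at most $b-1$, and its coefficient of
  $Y^{b-1}$ is $q_k$. By Lagrange interpolation,
  \[
    \frac{q_k}{c}=\sum_{j=1}^bW(y_j)\,\frac{Q(y_j)}{y_jP'(y_j)}.
  \]
  We conclude by the Cauchy--Schwarz inequality, since
  $|c\,y_1\cdots y_s|\,r^k\le M_r(P)$.
\end{proof}

The volume of $\Delta$ enters through the following estimate.

\begin{lemma}\label{lem:convex}
  Let $C\subset\RR^n\times\RR$ be a convex body with $0$ in its interior,
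  and let $b$ be the length of its projection to the last factor. Then
  \[
    \int_{\RR^n}\exp\Big(-2\inf_{t\in\RR}H_C(u,t)\Big)\,\dd u\ge
    \frac{2^n\,b}{(n+1)!\,\vol(C)}.
  \]
\end{lemma}

\begin{proof}
  Let $S=\{w\in\RR^n\mid(w,0)\in C\}$. By the minimax theorem,
  $\inf_tH_C(u,t)=H_S(u)$. Choose $w_1,\dots,w_n\in S-S$ for which
  $\delta=|\det(w_1,\dots,w_n)|$ is maximal. By Cramer's rule, the
  coordinates of any point of $S-S$ in this basis lie in $[-1,1]$. Hence
  \[
    H_S(u)+H_S(-u)=H_{S-S}(u)\le\sum_{i=1}^n|\langle w_i,u\rangle|,
  \]
  and so
  \[
    \int_{\RR^n}\e^{-2H_S(u)}\dd u
    =\int_{\RR^n}\frac{\e^{-2H_S(u)}+\e^{-2H_S(-u)}}{2}\,\dd u
    \ge\int_{\RR^n}\e^{-\sum_i|\langle w_i,u\rangle|}\dd u
    =\frac{2^n}{\delta}.
  \]
  The body $C$ contains a translate of each segment $[0,(w_i,0)]$, and
  also a segment whose projection to the last factor has length $b$.
  Normalize the mixed volume so that its value on $n+1$ copies of $C$ is
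  $(n+1)!\vol(C)$. Its value on these $n+1$ segments is then $b\,\delta$.
  The mixed volume is monotone \cite[\S5.1]{Sch}, so
  $b\,\delta\le(n+1)!\vol(C)$.
\end{proof}

\begin{proposition}\label{prop:arch}
  Let $A$ be an adjoint with leading term $z^m$, and let $v$ be an
  Archimedean place. Then
  \[
    \|\omega_A\|_v^2\ge\frac{(4\pi)^n}{V}\,\e^{-2\vartheta_v(m)}.
  \]
  The same holds for adjoints with coefficients in $\CC$, after
  extending scalars by an embedding that induces $v$.
\end{proposition}

\begin{proof}
  We work over $\CC$ and omit $v$ from the Ronkin functions. Write
  $m=(m',k)$. Then $A$ has degree $k$ in $y$, and $x^{m'}$ is the leading
  term of $A_k$. In particular $m'$ is a vertex of the Newton polytope of
  $A_k$, and \eqref{eq:vertex} gives
  \begin{equation}\label{eq:lead}
    \rho_{A_k}(u)\ge\langle m',u\rangle\quad\text{for all }u\in\RR^n.
  \end{equation}

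  For $x$ outside a proper algebraic subset of $(\CC^\times)^n$, the
  polynomial $f(x,\cdot)$ has $b$ distinct nonzero roots. This subset
  meets each torus $\{\e^{u+i\theta}\mid\theta\in[0,2\pi]^n\}$ in a set
  of measure zero. By \eqref{eq:residue},
  \[
    \|\omega_A\|_v^2=\int_{\RR^n}I(u)\,\dd u,\qquad
    I(u)=\int_{[0,2\pi]^n}\ \sum_{y\,:\,f(x,y)=0}
    \Big|\frac{A(x,y)}{y\,\partial_yf(x,y)}\Big|^2\dd\theta,
  \]
  where $x=\e^{u+i\theta}$.

  Fix $u\in\RR^n$ and $t\in\RR$. By Lemma~\ref{lem:onevar} with
  $r=\e^t$, the integrand of $I(u)$ is at least
  \[
    \frac1b\,\frac{|A_k(x)|^2\,\e^{2kt}}{M_{\e^t}(f(x,\cdot))^2}.
  \]
  By Jensen's formula, the mean over $\theta$ of
  $\log M_{\e^t}(f(x,\cdot))$ is $\rho_f(u,t)$. The convexity of the
  exponential and \eqref{eq:lead} then give
  \[
    I(u)\ge\frac{(2\pi)^n}{b}
    \exp\big(2\rho_{A_k}(u)+2kt-2\rho_f(u,t)\big)
    \ge\frac{(2\pi)^n}{b}\,\e^{-2\phi(u,t)},
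  \]
  with $\phi=\rho_f-\langle m,\cdot\rangle$. This holds for every $t$,
  which we may therefore choose according to $u$.

  By Lemma~\ref{lem:roof}, the function $\phi$ attains its minimum
  $\vartheta_v(m)$ at a point $(u_0,t_0)$, and
  \[
    \phi(u_0+u,t_0+t)\le\vartheta_v(m)+H_{\Delta-m}(u,t).
  \]
  Hence
  \[
    \|\omega_A\|_v^2\ge\frac{(2\pi)^n}{b}\,\e^{-2\vartheta_v(m)}
    \int_{\RR^n}\exp\Big(-2\inf_tH_{\Delta-m}(u,t)\Big)\,\dd u .
  \]
  Lemma~\ref{lem:convex}, applied to $C=\Delta-m$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Let $K$ be any number field containing the field $K_0$ of
  Lemma~\ref{lem:roof}(3), and let $E$ be the set in
  Definition~\ref{def:E}. For each $m\in E$ choose an adjoint $A^{(m)}$
  over $K$ with leading term $z^m$. The forms $\omega_{A^{(m)}}$ are a
  basis of $\Omega(X)$. Let $\eta$ be their exterior product.

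  Let $v$ be Archimedean. Gram--Schmidt orthogonalization, in increasing
  order of $m$, changes neither $\eta$ nor the leading terms of the
  adjoints. Applying Proposition~\ref{prop:arch} to the resulting
  orthogonal basis, we get
  \begin{equation}\label{eq:etaarch}
    -\log\|\eta\|_v\le\sum_{m\in E}\vartheta_v(m)
    +\frac{p_g}{2}\log\frac{V}{(4\pi)^n}.
  \end{equation}

  Let $v$ be finite. The localization of $\Lambda(X/K)$ at $v$ is a
  lattice over a discrete valuation ring, so it has a basis adapted to
  the filtration by leading exponents. Let $\beta_mz^m$, $m\in E$, be the
  leading terms of the corresponding adjoints. The exterior product of
  this basis is $(\prod_m\beta_m)\,\eta$, and it has norm $1$. By
  Proposition~\ref{prop:finite},
  \[
    \log|\beta_m|_v\le\rho_{f,v}(u)-\langle m,u\rangle
    \quad\text{for all }u\in(\log|K^\times|_v)^{n+1}.
  \]
  By the choice of $K$, the right-hand side is equal to $\vartheta_v(m)$
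  for some such $u$. Hence
  \begin{equation}\label{eq:etafin}
    -\log\|\eta\|_v=\sum_{m\in E}\log|\beta_m|_v
    \le\sum_{m\in E}\vartheta_v(m).
  \end{equation}

  The weights of the Archimedean places add up to $1$. Summing
  \eqref{eq:etaarch} and \eqref{eq:etafin} with the weights $n_v$, we
  bound $\hF(X/K)$ by the right-hand side of \eqref{eq:main}. As this
  holds for all $K\supset K_0$, we obtain \eqref{eq:main}. The bound
  \eqref{eq:coarse} follows from Lemma~\ref{lem:roof}(2).
\end{proof}

\begin{remark}
  The choice $u=0$ in Proposition~\ref{prop:finite} needs no field
  extension. Hence the right-hand side of \eqref{eq:coarse} also bounds
  $\hF(X/K)$, for every number field $K$ containing the coefficients of
  $f$.
\end{remark}

\section{Optimality, applications and comparisons}\label{sec:examples}

We first prove Theorem~\ref{thm:sharp}. Then we deduce
Theorem~\ref{thm:chow} and a bound for the Arakelov invariants of
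curves, and we compare our results with the earlier ones.

Set $N=n+2$ and let $Z_0,\dots,Z_{N-1}$ be homogeneous coordinates of
$\PP^{n+1}$, with $z_i=Z_i/Z_0$. For $d\ge N$, let $I_d$ be the set of
vectors $m=(m_0,\dots,m_{N-1})$ of positive integers with sum $d$. We
identify a homogeneous exponent with the exponent of $z$ obtained by
dropping $m_0$, and we write $\omega_m=\omega_{z^m}$. For a smooth
hypersurface of degree $d$, the forms $\omega_m$ with $m\in I_d$ are a
basis of $\Omega(X)$. A singular point of a hypersurface is
\emph{nondegenerate} if the Hessian of a local equation is nondegenerate
at this point.

\begin{lemma}\label{lem:nodal}
  Let $F$ be a primitive integral form of degree $d\ge N$ defining a
  smooth hypersurface $X$ of $\PP^{n+1}_\QQ$. Suppose that its reduction
  modulo $2$ is smooth, and that the geometric singular points of its
  reductions modulo odd primes are all nondegenerate. Then
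  \[
    \hF(X)\ge-\sum_{m\in I_d}\log\|\omega_m\|_\infty .
  \]
\end{lemma}

\begin{proof}
  By Hadamard's inequality, it is enough to show that the $\omega_m$ are
  integral over every number field $K$. They are global sections of the
  canonical sheaf $\cO(d-N)$ of the hypersurface
  $\cX\subset\PP^{n+1}_{\cO_K}$ defined by $F$. This scheme is smooth
  over $\cO_K$ outside finitely many closed points, of odd residue
  characteristic. By the Morse lemma, at each of them $\cX$ is given,
  after completion and an unramified base extension, by an equation
  \[
    Q(t_1,\dots,t_{n+1})=\varpi^k,
  \]
  with $Q$ a unimodular quadratic form, $\varpi$ a uniformizer and
  $k\ge1$.

  If $k=1$, the point is regular. If $k\ge2$, we blow it up. The
  exceptional divisor $D$ is a smooth quadric if $k=2$, and a cone over a
  smooth quadric otherwise. So the blow-up is regular along $D$, except
  possibly at the vertex of this cone, where its equation is
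  $Q=\varpi^{k-2}$. We have blown up a double point of a hypersurface in
  a regular scheme of dimension $n+2$, so the new canonical sheaf is the
  inverse image of the old one twisted by $(n-1)D$. Thus the $\omega_m$
  remain global sections. After finitely many steps we reach a projective
  regular model, and Lemma~\ref{lem:integral}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
  In the affine space over $\ZZ$ of forms of degree $d$, those having a
  degenerate singular point make up a closed cone $\mathcal B$. Over
  $\QQ$ it has codimension at least two, because the discriminant is
  irreducible and a general singular hypersurface has only a
  nondegenerate singular point.

  The form $F_0=\sum_iZ_i^d$ is smooth modulo the primes that do not
  divide $d$. Gabber's form $G=Z_0^d+\sum_{i=0}^{n}Z_iZ_{i+1}^{d-1}$ is
  smooth modulo those that divide $d$ \cite[\S11.4]{KS}: the vanishing
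  of its partial derivatives gives successively $Z_1=\dots=Z_{n+1}=0$,
  and then $G=0$ gives $Z_0=0$. The integral forms congruent to $G$
  modulo $d$ are Zariski dense. So one of them, say $F_1$, is smooth
  over $\QQ$ and spans with $F_0$ a pencil that avoids $\mathcal B$ over
  $\Qbar$. This pencil also avoids $\mathcal B$ modulo all primes outside
  a finite set $\mathcal S$, which we take to contain~$2$.

  Let $T$ run over the positive integers that are coprime to $d$ and
  divisible by every prime of $\mathcal S$ not dividing $d$, and set
  $F=d\,F_0+T\,F_1$. Modulo a prime that divides $d$ or lies in
  $\mathcal S$, this form is a nonzero multiple of whichever of $F_0$ and
  $G$ is smooth by the above. Modulo any other prime it is a member of
  the pencil. Hence Lemma~\ref{lem:nodal} applies.

  When $T\to\infty$, the form $F/T$ tends to the smooth form $F_1$, so
  the numbers $T\|\omega_m\|_\infty$ stay bounded. Therefore
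  $\hF(X)\ge p_g\log T-O(1)$. On the other hand
  $\h(f)\le\log T+O(1)$, and $\hF(X)\le p_g\h(f)+O(1)$ by
  \eqref{eq:coarse}. These three inequalities give the statement.
\end{proof}

We now turn to the family \eqref{eq:family}, with $d=Nq+1$. Let
$\nu_i$, $i\in\ZZ/N\ZZ$, be the exponent of $Z_i^{d-1}Z_{i+1}$, and let
$a=(q+1,q,\dots,q)$ be that of the last monomial.

\begin{lemma}\label{lem:simplex}
  \begin{enumerate}
  \item The polytope $\Delta$ is the simplex with vertices $\nu_i$, and
    $I_d$ is its set of interior lattice points. The barycentric
    coordinates of $m\in I_d$ satisfy
    \[
      \lambda_i(m)\ge\max\Big(\frac1V,\frac{m_i-1}{d-1}\Big).
    \]
  \item The integer $V$ is odd, and the vectors $\nu_i-a$ generate the
    lattice $M\simeq\ZZ^{n+1}$ of homogeneous exponents of degree zero.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Identify $\ZZ^N$ with the ring $\mathcal R=\ZZ[s]/(s^N-1)$, and set
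  $\Phi=1+s+\dots+s^{N-1}$. Then
  \[
    \nu_i=s^i(s+Nq),\qquad a=1+q\Phi,\qquad
    M=(s-1)\mathcal R\simeq\ZZ[s]/(\Phi).
  \]
  The differences $\nu_i-\nu_j$ generate the subgroup $J=(s+Nq)M$. The
  quotient $M/J$ is cyclic of order $|\Phi(-Nq)|$. This number is odd,
  since either $Nq$ is even or both $Nq$ and $N$ are odd. So the $\nu_i$
  span a simplex of odd normalized volume.

  Since $s$ acts on $M/J$ as an integer, every group between $J$ and $M$
  is an ideal. This applies to the group generated by the $\nu_i-a$. It
  contains $(s-1)(a-\nu_0)=(s-1)-(s-1)(s+Nq)$, hence also $s-1$, and so
  it is equal to $M$.

  Let $m\in I_d$ have barycentric coordinates $\lambda_i$ with respect to
  the $\nu_i$, so that $m_i=(d-1)\lambda_i+\lambda_{i-1}$. Let
  $\lambda^+$ and $\lambda^-$ be the largest and the smallest of them.
  From $1\le m_i\le d-2$ we get
  \[
    (d-1)\lambda^-\ge1-\lambda^+\quad\text{and}\quad
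    (d-1)\lambda^+\le d-2-\lambda^- .
  \]
  Hence $(d^2-2d)\lambda^+\le d^2-3d+1$, and so $\lambda^+<1$. It follows
  that $\lambda_i>(m_i-1)/(d-1)\ge0$. Thus all points of $I_d$, among
  them $a$, are interior to the simplex, which is therefore $\Delta$.
  Conversely, the interior points of $\Delta$ have positive coordinates.
  Finally, $V\lambda_i$ is a positive integer by Cramer's rule.
\end{proof}

\begin{lemma}\label{lem:reduction}
  The form \eqref{eq:family} satisfies the hypotheses of
  Lemma~\ref{lem:nodal}.
\end{lemma}

\begin{proof}
  Consider a singular point $Z$ over an algebraically closed field $k$.
  If $Z_i=0$, then $\partial F/\partial Z_i=Z_{i-1}^{d-1}$, so
  $Z_{i-1}=0$, and by iteration all coordinates vanish. Hence $Z$ lies in
  the torus. Set $t_i=Z^{\nu_i}\ne0$, $t_*=TZ^a$ and $w_i=\nu_i-a$. Then
  \[
    t_*+\sum_it_i=0\quad\text{and}\quad\sum_it_iw_i=0\text{ in }
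    M\otimes k .
  \]

  In characteristic $2$ we have $t_*=0$, so that
  $\sum_it_i(\nu_i-\nu_0)=0$. This is impossible because $V$ is odd. So
  the reduction modulo $2$ is smooth, and hence so is the generic fiber.

  In odd characteristic we have $t_*\ne0$. By Lemma~\ref{lem:simplex}(2)
  the $N$ vectors $w_i$ span the $(N-1)$-dimensional space $M\otimes k$,
  so every linear relation between them is proportional to $(t_i)_i$. On
  invariant vector fields, the Hessian of $F/Z^a$ is a nonzero multiple
  of
  \[
    (u,u')\longmapsto\sum_it_i\langle w_i,u\rangle\langle w_i,u'\rangle.
  \]
  If $u$ is in its kernel, then $(t_i\langle w_i,u\rangle)_i$ is such a
  relation, so $c=\langle w_i,u\rangle$ does not depend on $i$. Then
  $0=\sum_it_i\langle w_i,u\rangle=-c\,t_*$. Hence $c=0$ and $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
  We denote by $c_1,c_2,\dots$ positive constants depending only on $n$.
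  By Lemma~\ref{lem:simplex}(1) we have $E=I_d$. In view of
  Lemmas~\ref{lem:nodal} and~\ref{lem:reduction}, our task is to bound
  the norms $\|\omega_m\|_\infty$ from above.

  We begin with a lower bound for the gradient. Let $z$ be a complex
  point of $X$ in the torus and $Z=(1,z)$. Set $t_i=Z^{\nu_i}$,
  $t_*=TZ^a$ and $\mu=\max_i|t_i|$. The equation gives $|t_*|\le N\mu$.
  Since $a$ is a convex combination of the $\nu_i$, we also have
  $|t_*|\ge T\min_i|t_i|$. Hence $\min_i|t_i|\le\mu/2$. Now
  \[
    Z_i\frac{\partial F}{\partial Z_i}=(d-1)t_i+t_{i-1}+a_it_* .
  \]
  Choosing $i$ and $j$ with $|t_i|=\mu$ and $|t_j|\le\mu/2$, and using
  $|a_i-a_j|\le1$ and $q\ge8$, we obtain
  \[
    \Big|Z_i\frac{\partial F}{\partial Z_i}
    -Z_j\frac{\partial F}{\partial Z_j}\Big|
    \ge\Big(\frac{d-1}{2}-2-N\Big)\mu\ge\frac{d\,\mu}{4}.
  \]
  By Euler's identity, the $N$ numbers $Z_i\,\partial F/\partial Z_i$ add
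  up to zero. So there is $j\in\{1,\dots,n+1\}$ such that
  \begin{equation}\label{eq:gradient}
    \Big|z_j\frac{\partial f}{\partial z_j}\Big|\ge\frac{d\,\mu}{8N}
    \ge\frac{d}{8N^2}\,\e^{\tau(u)},
  \end{equation}
  where $u=(\log|z_1|,\dots,\log|z_{n+1}|)$ and
  $\tau(u)=\max(H_\Delta(u),\log T+\langle a,u\rangle)$.

  Fix $m\in I_d$. Set $\psi=\tau-\langle m,\cdot\rangle$,
  $\gamma=\min\psi$ and $\lambda(m)=\min_i\lambda_i(m)$. We have
  $\rho_{f,\infty}\le\tau+\log(N+1)$, and $\rho_{f,p}(0)=0$ for every
  prime $p$. Hence
  \begin{equation}\label{eq:gamma}
    \vartheta(m)-\log(N+1)\le\gamma\le\psi(0)=\log T .
  \end{equation}
  Since $\Delta$ contains $I_d$, it contains a segment of length
  $d-N\ge d/2$ in each coordinate direction. Therefore
  \[
    \psi(u)\ge\sum_i\lambda_i(m)\big(H_\Delta(u)-\langle\nu_i,u\rangle\big)
    \ge\lambda(m)\big(H_\Delta(u)+H_\Delta(-u)\big)
    \ge\frac{d\,\lambda(m)}{2}\max_j|u_j| .
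  \]
  Let $\kappa_j$ be the measure on $X(\CC)$ obtained by pulling back the
  Lebesgue measure in the coordinates $\log z_i$, $i\ne j$. The
  corresponding projection has degree at most $d$. So, for $r\ge0$,
  \[
    \kappa_j\{\psi\le\gamma+r\}\le
    d\,\Big(\frac{8\pi(\log T+r)}{d\,\lambda(m)}\Big)^n .
  \]
  On the set where \eqref{eq:gradient} holds for the index $j$, we use
  \eqref{eq:residue} with $z_j$ in the role of $y$. Together with
  \eqref{eq:gamma}, this gives
  \begin{align*}
    \|\omega_m\|_\infty^2
    &\le\frac{c_1}{d^2}\sum_j\int\e^{-2\psi}\,\dd\kappa_j
     =\frac{c_1}{d^2}\,\e^{-2\gamma}\sum_j\int_0^\infty
      2\e^{-2r}\,\kappa_j\{\psi\le\gamma+r\}\,\dd r\\
    &\le\frac{c_2}{d^{n+1}}\,\e^{-2\vartheta(m)}
      \Big(\frac{\log T}{\lambda(m)}\Big)^n .
  \end{align*}

  It remains to sum over $m$. For given $i$ and $k$, at most $d^n$ points
  of $I_d$ have $m_i=k$. By Lemma~\ref{lem:simplex}(1), and since
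  $V\le d^{n+1}$ and $p_g=\binom{d-1}{n+1}$,
  \[
    \sum_{m\in I_d}\log\frac{1}{\lambda(m)}\le
    Nd^n\Big(\log V+\sum_{k=2}^d\log\frac{d-1}{k-1}\Big)
    \le c_3\,d^{n+1}\le c_4\,p_g .
  \]
  As $T\ge8$, Lemma~\ref{lem:nodal} yields
  \[
    \hF(X)\ge\sum_{m\in I_d}\vartheta(m)+\frac{p_g}{2}\log(d^{n+1})
    -c_5\,p_g\log\log T .
  \]
  Comparing with \eqref{eq:main} proves the first assertion. The second
  one follows from these two inequalities and from
  $0\le\vartheta\le\h(f)\le\log(T+N)$.
\end{proof}

To pass to higher codimension we project to a hypersurface. Taking roots
of unity as the coefficients of the projection avoids any loss in the
height.

\begin{proof}[Proof of Theorem \ref{thm:chow}]
  We may assume that $p_g\ge1$, so that $r\ge n+1$, and that $X$ meets
  the chart $\mathbb A^r$ where the first coordinate is nonzero. Recall
  that $\Ch_X$ is a polynomial in the coefficients of $n+1$ linear forms,
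  which vanishes when they have a common zero on $X$. For a matrix
  $\zeta=(\zeta_{ij})$ of size $(n+1)\times r$, set
  \[
    C(z,\zeta)=\Ch_X\big((-z_i,\zeta_{i1},\dots,\zeta_{ir})_{1\le i\le n+1}\big).
  \]
  Then $\h(C)=\h(\Ch_X)$. For $\zeta$ in a dense Zariski open set $U$,
  the polynomial $C(\cdot,\zeta)$ is nonzero, and the linear map $\zeta$
  sends $X\cap\mathbb A^r$ birationally onto a hypersurface of degree at
  most $d$. This hypersurface meets the torus, since $p_g\ge1$. Its
  equation divides $C(\cdot,\zeta)$, and the Mahler height is additive
  and nonnegative. By \eqref{eq:coarse}, it is therefore enough to show
  that
  \begin{equation}\label{eq:inf}
    \inf_{\zeta\in U(\Qbar)}\h(C(\cdot,\zeta))\le\h(C).
  \end{equation}

  Let $K$ be a number field containing the coefficients of $C$, and let
  $h_0$ be the contribution of the finite places to $\h(C)$. Fix
  $\varepsilon>0$. For each embedding $\sigma\colon K\to\CC$, consider
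  the continuous function
  \[
    G_\sigma(\zeta)=\frac{1}{(2\pi)^{n+1}}\int_{[0,2\pi]^{n+1}}
    \log\big(\varepsilon+|C^\sigma(\e^{i\theta},\zeta)|\big)\,\dd\theta
  \]
  on the compact torus of matrices with entries of modulus $1$. Let $K_l$
  be the extension of $K$ generated by the $l$-th roots of unity. If the
  entries of $\zeta$ are such roots, then
  \[
    \h(C(\cdot,\zeta))\le h_0+\frac{1}{[K_l:\QQ]}
    \sum_{\sigma\colon K_l\to\CC}G_{\sigma|_K}(\sigma\zeta)
  \]
  whenever $\zeta\in U$. The right-hand side is bounded uniformly in $l$
  and $\zeta$, and the proportion of these matrices lying outside $U$
  tends to $0$ as $l\to\infty$. Its mean over all of them is a Riemann
  sum, which tends to $h_0+[K:\QQ]^{-1}\sum_\sigma\int G_\sigma$, the
  integral being taken with respect to the Haar probability measure. This
  number thus bounds the infimum in \eqref{eq:inf}. By monotone
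  convergence it tends to $\h(C)$ as $\varepsilon\to0$.
\end{proof}

For a curve $X$ of genus $g\ge2$, let $e(X)$ be the stable
self-intersection of its Arakelov dualizing sheaf. Let $\mathfrak d(X)$
be its stable discriminant, that is, the sum over the finite places of
the number of singular points in the geometric fiber of the semistable
minimal regular model, times the logarithm of the cardinality of the
residue field. Both are divided by the degree of the base field, and
both are nonnegative \cite{Fal84}.

\begin{corollary}\label{cor:arakelov}
  With the notation of Theorem~\ref{thm:main}, suppose that $X$ is a
  curve of genus $g\ge2$. Then
  \[
    e(X)+\mathfrak d(X)<12\,g\,\h(f)+6\,g\log\frac{\pi V}{2}.
  \]
\end{corollary}

\begin{proof}
  The arithmetic Noether formula \cite{Fal84,MB} states that
  \[
    12\hF(X)=e(X)+\mathfrak d(X)+\delta(X)-4g\log(2\pi),
  \]
  where $\delta(X)$ is the mean of Faltings' delta invariant over the
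  complex embeddings. Wilms \cite{Wil} proved that this invariant is
  larger than $-2g\log(2\pi^4)$ for every compact Riemann surface of
  genus $g$. Hence $e(X)+\mathfrak d(X)<12\hF(X)+6g\log(2\pi^2)$, and we
  conclude by \eqref{eq:coarse}.
\end{proof}

We end by comparing these bounds with earlier work. For smooth plane
curves of a fixed degree, the Hodge determinant has degree $g$ on the
space of equations, so the coefficient $g$ in \eqref{eq:plane} is the
expected one. In a fixed family, Faltings' comparison between his height
and a height on the moduli space \cite{Fal83} gives a bound that is
linear in $\h(f)$, with constants that depend on the family in an
unspecified way. The point of Theorem~\ref{thm:main} is its uniformity
in the degree and in the singularities.

The explicit bound that follows from \cite{Rem} and \cite{Paz} is the one
used by de Jong and R\'emond in their proof of the effective Shafarevich
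conjecture for cyclic covers \cite{dJR}. A factor $8^{(11g)^38^g}$ of the
same origin appears in the work of Javanpeykar and von K\"anel on
Szpiro's small points conjecture \cite{JvK}. For a plane model,
\eqref{eq:plane} replaces such a coefficient by $g$, and
Theorem~\ref{thm:sharp}(1) shows that it cannot be lowered further.

Finally, Javanpeykar's theorem \cite{Jav} bounds $\hF(X)$, $e(X)$ and
$\mathfrak d(X)$ polynomially in the Belyi degree. It needs no equation,
and it is not implied by our results. When the curve is given by an
equation, however, it has to be combined with an effective version of
Belyi's theorem, and the resulting bounds are exponential in the height
of the branch points, see \cite[\S4]{JvK}. Theorem~\ref{thm:main} and
Corollary~\ref{cor:arakelov} bound the same three invariants linearly in
$\h(f)$ and in $\log V$.

\end{document}
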